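\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\begin{document}
\title{Localization for Randomly Displaced Wells Without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove spectral and dynamical localization at the bottom of the spectrum for the random
displacement model with attractive wells, in every dimension $d\ge2$. The lattice and the
shape of the wells are arbitrary, provided the undisplaced wells are disjoint, and there is
no small or large parameter. The law of the displacements need only have compact support
with nonempty interior.

Localization is also obtained for laws with finitely many atoms, if these are sufficiently
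dense in a ball.
\end{abstract}

\maketitle

\section{Introduction}

We first recall a rigidity theorem of Damanik, Killip, and Simon \cite{dks}, which
builds on \cite{dhks}: in one or two dimensions, if $H$ has a bounded positive ground state
and neither $H+V$ nor $H-V$ has spectrum below its energy, then $V=0$. Their proof adds the
energies of trial functions for the two opposite perturbations. The term of unknown sign
drops out, and what is left can be made negative. We use a mean value argument with a similar cancellation to prove Anderson
localization in a model where the lack of a sign has been the main obstacle.

Let $\Gamma$ be a lattice in $\R^d$, $d\ge2$. The random displacement model is
\begin{equation}\label{E:model}
H_\omega=-\Delta-\sum_{j\in\Gamma}q(x-j-\omega_j)
\end{equation}
on $L^2(\R^d)$, where the $\omega_j\in\R^d$ are independent with a common compactly
supported law $\mu$. It describes an electron in a crystal whose ions have left their
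equilibrium positions. We assume throughout that $q\ge0$ is Riemann integrable with
$\int q>0$, that its essential support $K$ is compact, and that the sets $K+j$,
$j\in\Gamma$, are disjoint. The displaced wells may overlap. We write $E_0$ for the infimum
of the almost sure spectrum.

In one dimension, localization is known from \cite{bs,dss}. In higher dimensions the usual
proofs of Lifshitz tails and of the Wegner estimate both fail, because $H_\omega$ is not
monotone in $\omega_j$. Klopp \cite{k} proved localization in a semiclassical regime.
Ghribi and Klopp \cite{gk} treated small displacements in a generic periodic background.

The only nonperturbative result that we know of is due to Klopp, Loss, Nakamura, and Stolz
\cite{klns}; see also their survey \cite{klns2}. They allow $q$ of either sign, but require
that $\Gamma=\Z^d$, that $q$ be even in each coordinate, and that the wells never overlap.
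The displacements must range in a cube whose corners belong to $\supp\mu$, with a $C^1$
density near these corners. The symmetry is essential to their method: it permits Neumann
bracketing, which identifies the minimizing configurations \cite{bls} and leads to Lifshitz
tails \cite{kn}. Thus localization has remained open, as far as we know, for asymmetric
wells, for the triangular lattice, and even for a radial well on $\Z^d$ displaced uniformly
in a ball. Our first theorem settles these cases for attractive wells.

Let $\mathbf 1_x$ be the indicator function of the lattice cell centered at $x\in\Gamma$.

\begin{theorem}\label{T:main}
Suppose that $\supp\mu$ has nonempty interior. Then there are $\gamma,\zeta,C>0$ such
that, almost surely, the spectrum of $H_\omega$ in $[E_0,E_0+\gamma]$ is pure point with
exponentially decaying eigenfunctions. If $\Pi_\omega$ is the spectral projection for this
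interval, then
\begin{equation}\label{E:dyn}
\EE\,\sup_{t\in\R}\bigl\|\mathbf 1_x e^{-itH_\omega}\Pi_\omega\mathbf 1_y\bigr\|
\le Ce^{-|x-y|^\zeta},\qquad x,y\in\Gamma .
\end{equation}
\end{theorem}

No continuity of $\mu$ is assumed. In fact, finitely many positions are enough:

\begin{theorem}\label{T:finite}
For every closed ball $B$ there is $\varepsilon=\varepsilon(\Gamma,q,B)>0$ with the
following property. If $\supp\mu\subset B$ and every point of $B$ has distance less than
$\varepsilon$ from $\supp\mu$, then the conclusions of Theorem~\ref{T:main} hold.
\end{theorem}

\noindent\textit{Remark.} The sign of $q$ is used in an essential way, so repulsive wells
without symmetry are not covered. Neither are laws with only a few atoms, such as those
carried by the corners of a cube.

\medskip

We do not determine $E_0$ or the minimizing configurations. Instead we compare the
displacements $a$ and $-a$ of one well. The force on the well cancels, and after averaging
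over $a$ the remainder has a sign. Hence a well that has room to move can always lower the
energy by a definite amount. This is related to the tendency of wells to move to the
boundary found in \cite{bls}, and to the version of Earnshaw's theorem for Casimir forces in
\cite{rke}. Applied to ground states, it gives a substitute for Lifshitz tails. Let
$\lambda_L$ be the lowest Dirichlet eigenvalue of $H_\omega$ on a box of $(2L+1)^d$ cells.

\begin{theorem}\label{T:tail}
Under the hypotheses of either theorem above, there are $C,c>0$ such that
$$
\PP(\lambda_L<E_0+\eta)\le CL^d\exp\bigl(-c|\log\eta|^d\bigr),\qquad L\ge1,\quad 0<\eta<1 .
$$
\end{theorem}

The same comparison applies to solutions that change sign, and there it replaces the Wegner
estimate in a multiscale analysis of the type introduced in \cite{fs,vdk}. The use of
quantitative unique continuation for singular disorder is due to Bourgain and Kenig
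\cite{bk}; see also \cite{gkl}. Extracting discrete variables from a general law follows
\cite{agkw}. Removing resonances one at a time while revealing the disorder outwards is an
idea of Imbrie \cite{i}, and related lattice work includes \cite{ds,llz,lsz}. These works
rely on monotonicity, so we give the multiscale argument in full.

We call the points of $\Gamma$ sites. We fix a basis of $\Gamma$ and let $|x|$ be the
maximum norm in that basis, while $B_r(x)$ is a Euclidean ball and $B_r=B_r(0)$. The box of
integer radius $L\ge0$ about a site $x$ is $\Lambda_L(x)=\{y:|y-x|<L+\frac12\}$, and
$\Lambda_L=\Lambda_L(0)$. We write $\|\phi\|_S$ for the norm in $L^2(S)$ and
$[\phi]_x=\|\phi\|_{\Lambda_0(x)}$. Quadratic forms are denoted by
$\langle\phi|H|\phi\rangle$. Solutions are real and locally $H^2$, and solutions on a box
are also required to be square integrable. Constants $C,c>0$ may change from line to line.

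Section~\ref{S:2} contains the variational estimate and the proof of
Theorem~\ref{T:tail}. The multiscale analysis is carried out in Section~\ref{S:3}.
Theorems~\ref{T:main} and~\ref{T:finite} are deduced in Section~\ref{S:4}.

\section{Moving a Well in Opposite Directions}\label{S:2}

For a test function $g$, the form $\langle g|H_\omega|g\rangle$ is a continuous function of
finitely many $\omega_j$. Therefore
\begin{equation}\label{E:all}
H_\omega\ge E_0\quad\text{for every }\omega\in(\supp\mu)^\Gamma .
\end{equation}
In particular $E_0\le E_{\rm per}$, the bottom of the spectrum for constant $\omega$.
Moreover, $E_{\rm per}<\inf\sigma(-\Delta-q)\le0$. Indeed, $E_{\rm per}<0$ because the
periodic potential has negative mean; and if $-\Delta-q$ has negative spectrum, its positive
ground state serves as a trial function. Fix $E_1$ strictly between $E_{\rm per}$ and
$\inf\sigma(-\Delta-q)$. Let $I=[-V_\infty,E_1]$, where $V_\infty$ is a bound for the
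potential in \eqref{E:model}. In Theorem~\ref{T:finite} we take $V_\infty$ to depend only on
$\Gamma,q,B$.

Translating $\mu$ merely translates the operator. So we may assume that $B_{3\delta}$ is
contained in $\supp\mu$ (for Theorem~\ref{T:main}) or in $B$ (for Theorem~\ref{T:finite}).
We take $\delta$ so small that the lattice translates of $U=K+B_{5\delta}$ are disjoint.

As in \cite{dks}, cutoffs are handled by Jacobi's identity, which follows from one
integration by parts.

\begin{lemma}\label{L:jacobi}
Let $H=-\Delta+V$ with $V$ bounded. If $\psi$ is real and locally $H^2$, and $\theta$ is
real, Lipschitz, and compactly supported, then
$$
\langle\theta\psi|H-E|\theta\psi\rangle=\int\theta^2\psi\,(H-E)\psi+\int(\nabla\theta)^2\psi^2 .
$$
\end{lemma}

Here is the main estimate. The left side of \eqref{E:gain} is the change in energy when the
well is moved from $a_0$ to $a_s$ and $\phi$ is replaced by $\phi+\chi$.

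\begin{lemma}\label{L:move}
There are $\varepsilon\in(0,\delta/4)$, points $b_0=0$ and $b_1,\dots,b_n\in B_{3\delta}$,
and constants $R,C,c$, depending only on $\Gamma,q,\delta,I$, with the following property.
Let $a_s\in B_\varepsilon(b_s)$ and $q_s=q(\cdot-a_s)$ for $0\le s\le n$. Let $E\in I$, let
$(-\Delta-q_0-E)\phi=0$ on $U$, and put $M^2=\sum_{s=0}^n\int q_s\phi^2$. Then
\begin{equation}\label{E:mass}
M\ge c\,\|\phi\|_{K+B_{2\delta}},
\end{equation}
and there are $s\ge1$ and a real $\chi\in H^1_0(\Lambda_R)$ with $\|\chi\|\le CM$ such that
\begin{equation}\label{E:gain}
\langle\chi|-\Delta-q_s-E|\chi\rangle-\langle2\chi+\phi,f\rangle\le-cM^2,
\qquad f=(q_s-q_0)\phi .
\end{equation}
\end{lemma}

\begin{proof}
Partition $B_{3\delta}$ into measurable sets $P_1,\dots,P_n$ of diameter less than
$\varepsilon$ and choose $b_s\in P_s$. As $q$ is Riemann integrable,
$\sum_{s\ge1}\operatorname{vol}(P_s)q_s(x)$ tends to $\int_{B_{3\delta}}q(x-a)\,da$ as
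$\varepsilon\to0$, uniformly in $x$ and in all choices made. The limit is continuous and
positive on the closure of $K+B_{2\delta}$. So for small $\varepsilon$,
\begin{equation}\label{E:cover}
\sum_{s\ge1}\operatorname{vol}(P_s)\,q_s\ge c_0\quad\text{on }K+B_{2\delta},
\end{equation}
with $c_0>0$ independent of $\varepsilon$. This gives \eqref{E:mass}.

Let $G=(-\Delta-E)^{-1}$ and $G_s=(-\Delta-q_s-E)^{-1}$. These operators are positive and
uniformly bounded for $E\in I$. The incident wave $v=\phi-G(q_0\phi)$ solves
$\Delta v=|E|v$ on $U$. Define a Hilbert seminorm on $L^2(K)$ by
$$
\|g\|_*^2=\int qg^2+\bigl\langle qg,(-\Delta-q-E)^{-1}qg\bigr\rangle ;
$$
its square is comparable to $\int qg^2$. Put $v_a=v(\cdot+a)$, $t(a)=\|v_a\|_*$, and
$T=\max_{s\ge1}t(a_s)$.

By \eqref{E:cover}, $\|v\|_{K+B_{2\delta}}\le CT$. Interior gradient estimates then show
that $t$ is Lipschitz on $B_{3\delta/2}$ with constant $C_0T$, where $C_0$ is independent of
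$\varepsilon$. Hence
\begin{equation}\label{E:lip}
t(a)\le(1+2C_0\varepsilon)T\quad\text{for }a\in B_\delta,
\qquad t(a_0)\le t(0)+C_0\varepsilon T .
\end{equation}

Now add the contributions of opposite displacements. The cross terms cancel:
$$
t(a)^2+t(-a)^2=2\bigl\|\tfrac12(v_a+v_{-a})\bigr\|_*^2+2\bigl\|\tfrac12(v_a-v_{-a})\bigr\|_*^2 .
$$
By the mean value property for $\Delta v=|E|v$, the average of $\frac12(v_a+v_{-a})$ over
$a\in B_\delta$ equals $\beta v$ on $K$. Here $\beta$ is the average of
$\cosh(\sqrt{|E|}\,a\cdot e)$, with $e$ a unit vector, so $\beta>1$ uniformly in $E\in I$.
By convexity, the average of $t(a)^2$ is at least $\beta^2t(0)^2$. In view of
\eqref{E:lip}, we can fix $\varepsilon$ so small that
\begin{equation}\label{E:strict}
t(a_0)\le\vartheta T
\end{equation}
with a constant $\vartheta<1$.

Choose $s\ge1$ with $t(a_s)=T$. For $i\in\{0,s\}$ let $\phi_i=v+G_i(q_iv)$. Then
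$$
\phi_i=v+G(q_i\phi_i),\qquad \langle q_i\phi_i,v\rangle=t(a_i)^2,\qquad \phi_0=\phi .
$$
These relations and \eqref{E:strict} show that $M$ and $T$ are comparable. The function
$\chi'=G_s(q_sv)-G_0(q_0v)$ obeys $\|\chi'\|\le CT$ and $(-\Delta-q_s-E)\chi'=f$ on $\R^d$.
With $\chi'$ in place of $\chi$, the left side of \eqref{E:gain} is therefore
$$
-\langle\phi_s,(q_s-q_0)\phi_0\rangle
=\langle q_0\phi_0,v\rangle-\langle q_s\phi_s,v\rangle\le-(1-\vartheta^2)T^2,
$$
where we used the symmetry of $G$. Finally let $\chi=\theta\chi'$, where $\theta=1$ on $U$,
$\theta$ is supported in $\Lambda_R$, and $(\nabla\theta)^2\le CR^{-2}$. By
Lemma~\ref{L:jacobi} this raises the left side by at most $CR^{-2}T^2$. A large $R$ gives
\eqref{E:gain}.
\end{proof}

This $\varepsilon$ is the one in Theorem~\ref{T:finite}. Under the hypotheses of either
Theorem~\ref{T:main} or Theorem~\ref{T:finite}, every ball $B_\varepsilon(b_s)$ has positive
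$\mu$-measure, and from now on we treat the two cases together.

Enlarge $R$ so that $\Lambda_R$ contains $U$ and $K+\supp\mu$. Then the operator on
$\Lambda_L(x)$ depends only on the $\omega_j$ with $|j-x|\le L+R$. Call a site $j$
\emph{isolated} if $\omega_k\in B_\varepsilon$ for $0<|k-j|\le2R$. In this case no other
well meets $U+j$. If also $\omega_j\in B_\varepsilon$, then Lemma~\ref{L:move}, translated
by $j$, applies to solutions of $H_\omega\phi=E\phi$, with $a_0=\omega_j$. Let $H^s$ be the
operator with $\omega_j$ replaced by $a_s$. Since the other wells are attractive,
\eqref{E:gain} implies
\begin{equation}\label{E:gain2}
\langle\chi|H^s-E|\chi\rangle-\langle2\chi+\phi,f\rangle\le-cM^2,\qquad f=(H^0-H^s)\phi .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:tail}]
Let $\rho$ be a large integer. Enlarging the box lowers $\lambda_L$, so we may replace it by
a box $\Lambda$ tiled by $(2L+1)^d$ boxes $\Lambda_\rho(y)$. Outside an event of probability
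$(2L+1)^de^{-c\rho^d}$, each tile has an isolated site $j$ with $|j-y|\le\rho/2$ and
$\omega_j\in B_\varepsilon$. Choose one such site in each tile.

Let $\phi>0$ be the normalized Dirichlet ground state on $\Lambda$ and $E$ its energy.
Suppose that $E\le E_1$. Fix $a_s\in B_\varepsilon(b_s)\cap\supp\mu$ for $s\ge1$, and move
each chosen well as in Lemma~\ref{L:move}. This produces a configuration $\omega'$,
numbers $M_j$, and functions $\chi_j$ supported in the disjoint boxes $\Lambda_R(j)$. For
$g=\phi+\sum\chi_j$ we have $\|g\|\le C$. By \eqref{E:all} and \eqref{E:gain2},
$$
(E_0-E)\|g\|^2\le\langle g|H_{\omega'}-E|g\rangle\le-c\sum M_j^2 .
$$

Since $\|\nabla\phi\|\le C$, Hardy's inequality shows that half of the mass of $\phi$ lies
at distance at least $c$ from $\partial\Lambda$. If $x$ is such a point and $j$ is the
chosen site of its tile, then Harnack's inequality along a segment, together with
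\eqref{E:mass}, gives $\phi(x)\le e^{C\rho}M_j$. Thus $\sum M_j^2\ge e^{-C\rho}$, and so
$E-E_0\ge e^{-C\rho}$. The last bound also holds if $E>E_1$. Taking
$\rho=\lfloor|\log\eta|/C\rfloor$ proves the theorem for small $\eta$, which is sufficient.
\end{proof}

\section{Decay of Solutions at a Fixed Energy}\label{S:3}

We begin by recalling the unique continuation estimate of \cite{bk}, in a form contained in
\cite[Section~3]{bkl}.

\begin{prop}\label{P:uc}
Let $V$ be real and bounded. There are $C,\rho_0>0$, depending only on $d$ and on a bound
for $V$, such that the following holds. Let $Q\ge2$, let
$\Theta\subset B_Q(x_0)\setminus B_1(x_0)$ be measurable, let $\Omega\supset B_{CQ}(x_0)$ be
open, and let $\psi\in H^2(\Omega)$ be real with $\|\psi\|_\Theta>0$. Then for
$0<\rho\le\rho_0$,
$$
(\rho/Q)^{C\left(Q^{4/3}+\log(\|\psi\|_\Omega/\|\psi\|_\Theta)\right)}\|\psi\|_\Theta^2
\le\|\psi\|^2_{B_\rho(x_0)}+\|(-\Delta+V)\psi\|_\Omega^2 .
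$$
\end{prop}

Let $E\in I$ and let $L$ be large. Taking $\Theta=\Lambda_L$ and $\Omega=\R^d$, we get
$\|\psi\|\le e^{L^{7/5}}\|(H_\omega-E)\psi\|$ for $\psi$ compactly supported in $\Lambda_L$.
Cutting off a solution $\phi$ on $\Lambda_L$, we deduce that
\begin{equation}\label{E:inside}
\|\phi\|_{\Lambda_L}\le e^{L^{3/2}}\|\phi\|_{\Lambda_L\setminus\Lambda_{L-1}} .
\end{equation}
By duality we also obtain, for each $g\in L^2(\Lambda_L)$, a function $u$ with
\begin{equation}\label{E:solve}
(H_\omega-E)u=g\ \text{ on }\Lambda_L,\qquad\|u\|\le e^{L^{7/5}}\|g\| .
\end{equation}

Let $L_0$ be a large integer and put
$$
\gamma=L_0^{-1/4},\qquad A=150(d+1),\qquad\alpha=Ad+d+1 .
$$
In this section $E\in[E_0,E_0+\gamma]\subset I$ is fixed, and solutions are solutions of
$H_\omega\phi=E\phi$. Constants do not depend on $L_0$ or $E$, and all assertions are for
$L_0$ sufficiently large, independently of $E$. A site $x$ is \emph{$L$-regular} if every
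solution on $\Lambda_L(x)$ obeys
$$
[\phi]_x\le e^{-\gamma L-L^{3/4}}\max_{|y-x|\le L}[\phi]_y .
$$
By \eqref{E:solve}, a solution persists, with a small change in $L^2$, when $\omega$ is
changed slightly. So irregularity is an open condition, and hence measurable. The same
applies to the conditions $\nu_k\ge p$ below.

\begin{prop}\label{P:msa}
A given site fails to be $L$-regular with probability at most $L^{-\alpha}$ if $L\ge L_0$,
and at most $2\exp(-\lfloor L^{1/A}\rfloor)$ if $L\ge L_0^A$.
\end{prop}

The proof is by induction. To prepare the inductive step, fix $\ell\ge L_0$ and assume the
first bound for $L_0\le L\le\ell$. Set
$$
\tau=e^{-\sqrt\ell},\quad w=\ell^3,\quad D=w^{d+1},\quad
N=D^{12},\quad W=D^{13},\quad J=4D^{15}.
$$

We realize $\omega_j$ as $a_{j,\sigma_j}$, where $a_{j,0},\dots,a_{j,n}$ have law $\mu$,
$\sigma_j$ is uniform on $\{0,\dots,n\}$, and all these variables are independent. Setting
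one $\sigma_j$ to a prescribed value does not change the law of $\omega$. Call $j$ a
\emph{pivot} if
\begin{itemize}
\item[(a)] $j$ is isolated and $a_{j,s}\in B_\varepsilon(b_s)$ for $0\le s\le n$,
\end{itemize}
and if, for each of the $n+1$ values of $\sigma_j$,
\begin{itemize}
\item[(b)] $H_\omega\ge E_0+2\gamma$ on $H^1_0(\Lambda_{4L_0}(j))$;
\item[(c)] every site $x$ with $2L_0\le|x-j|\le2\ell$ is $\lfloor|x-j|/2\rfloor$-regular.
\end{itemize}
Condition (a) has a fixed positive probability. By Theorem~\ref{T:tail} and the inductive
hypothesis, the probability that (b) or (c) fails tends to zero as $L_0\to\infty$, uniformly
in $\ell$. So $j$ is a pivot with probability at least $c$. This event depends only on the
sites within distance $5\ell$.

A site is \emph{good} if there is a pivot within distance $\ell^2$, and if it is
$\ell$-regular and remains so after any change of a single $\sigma_j$. Otherwise it is
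\emph{bad}. This depends only on the sites within distance $2\ell^2$, and
\begin{equation}\label{E:bad}
\PP(x\text{ is bad})\le C\ell^{d-\alpha}+e^{-c\ell^d}\le C\ell^{d-\alpha}.
\end{equation}

A \emph{collar} is a family of boxes $\Omega_k=\Lambda_{r_k}(z)$, $0\le k\le J+1$, with
$r_k=r_0+kw$ and $r_{J+1}\le D^{16}$. It is \emph{clean} if $\Omega_{J+1}$ contains at most
$w^d$ bad sites and all of them lie in the core $\Omega_0$. Write
$S_k=\Omega_k\setminus\Omega_{k-1}$ and $\|\phi\|_k=\|\phi\|_{S_k}$. We say that $\phi$
\emph{falls at} $k$ if $\|\phi\|_k<\|\phi\|_{k-1}$. For $k\ge2$, let $\nu_k$ be the largest
dimension of a space of solutions on $\Omega_k$ whose nonzero elements all fall at $k$.
This number counts the resonances of the core that are still unresolved at radius $r_k$. It
depends only on the operator on $\Omega_k$.

\begin{lemma}\label{L:shell}
Suppose that all sites of $\Omega_{J+1}\setminus\Omega_0$ are $\ell$-regular. Let
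$2\le k\le J$ and let $\phi$ be a solution on $\Omega_{k+1}$.
\begin{itemize}
\item[(i)] If $\phi$ falls at $k+1$, then it falls at $k$ and
$\|\phi\|_k\le\tau\|\phi\|_{k-1}$.
\item[(ii)] If $\phi$ does not fall at $k$, then $\|\phi\|_k\le\tau\|\phi\|_{k+1}$, so it
does not fall at $k+1$.
\end{itemize}
If the collar is clean, then $D\ge\nu_2\ge\nu_3\ge\dots\ge\nu_J$.
\end{lemma}

\begin{proof}
Summing the squared regularity inequality over $S_k$ gives
$$
\|\phi\|_k^2\le(2\ell+1)^de^{-2\ell^{3/4}}
\bigl(\|\phi\|_{k-1}^2+\|\phi\|_k^2+\|\phi\|_{k+1}^2\bigr).
$$
Hence $\|\phi\|_k\le\tau\max(\|\phi\|_{k-1},\|\phi\|_{k+1})$. This proves (i) and (ii), and
(i) gives the monotonicity of $\nu_k$.

Let $Z$ be the set of bad sites in $\Omega_1$. If $\phi$ falls at $2$, then
$$
\|\phi\|_{\Omega_2}^2\le2\|\phi\|_{\Omega_1}^2
\le2\sum_{x\in Z}[\phi]_x^2+2\tau^2\|\phi\|_{\Omega_2}^2 .
$$
Let $\phi_1,\dots,\phi_p$ be such solutions, orthonormal in $L^2(\Omega_2)$. Evaluation at a
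point $y\in\Omega_1$ is a uniformly bounded functional on solutions, so
$\sum_i\phi_i(y)^2\le C$. Summing the last display over $i$ yields
$p\le C\,\#Z\le Cw^d\le D$.
\end{proof}

The next lemma says that moving one well resolves a resonance, and that this well can be
located in advance up to a distance $4w$. In it, $\kappa$ is a large integer constant.

\begin{lemma}\label{L:drop}
Suppose that the collar is clean, $W+2\le k\le J-W$, and $\nu_{k-W}=p\ge1$. Let $\phi_*$ be
a solution on $\Omega_k$ that falls at $k$ and obeys
\begin{equation}\label{E:doubling}
\|\phi_*\|_{k-\kappa}\le e^N\|\phi_*\|_{k-2}.
\end{equation}
Let $x_*$ maximize $[\phi_*]_x$ over the sites of $S_{k-2}$. Then there is a site $j$ with
$|j-x_*|\le4w$ and $|j-z|>r_k+R$ such that $\nu_{k+W}<p$ for some value of $\sigma_j$.
\end{lemma}

\begin{proof}
There is a site $y$ with $|y-z|=r_k+\lfloor w/2\rfloor$ and $|y-x_*|\le7w/2$. It is good, so
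there is a pivot $j$ within distance $\ell^2$ of it. Then $|j-x_*|\le4w$ and
$\Lambda_{4L_0}(j)\subset S_{k+1}$. Let $H^s$ be the operator with $\sigma_j=s$. These
operators agree on $\Omega_k$, and parts (i) and (ii) of Lemma~\ref{L:shell} apply to each
of them. Suppose, for a contradiction, that each $H^s$ has a $p$-dimensional space $Y^s$ of
solutions on $\Omega_{k+W}$ whose nonzero elements fall at $k+W$.

\smallskip
\noindent\textit{Step 1: matching the solutions.}
On the solutions on $\Omega_{k-W}$, the quadratic form
$\|\phi\|_{k-W}^2-\|\phi\|_{k-W-1}^2$ has negative index $p$. Let $X$ be the orthogonal
complement, for this form, of a negative subspace of dimension $p$. Then $X$ has codimension
$p$, and none of its elements falls at $k-W$. By (i), the restriction of $Y^s$ is a
complement of $X$. So there is $\phi^s\in Y^s$ such that $\phi^s-\phi_*$ does not fall at
$k-W$.

Normalize $\|\phi_*\|_{k-2}=1$. By (ii) and then (i),
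$$
\|\phi^s-\phi_*\|_{k-2}\le\tau\bigl(\|\phi^s\|_{k-1}+\|\phi_*\|_{k-1}\bigr)
\le\tau^2\bigl(\|\phi^s\|_{k-2}+1\bigr).
$$
Thus $\|\phi^s\|_{k-2}\le2$. Using (i) and (ii) again,
\begin{equation}\label{E:match}
\begin{gathered}
\|\phi^s-\phi_*\|_i\le3\tau^2\quad(k-W\le i\le k-2),\\
\|\phi^s\|_i\le2\tau\quad(k-1\le i\le k+W),\qquad\|\phi^s\|_{k+W}\le\tau^W .
\end{gathered}
\end{equation}
Apply Lemma~\ref{L:move} to $\phi^0$ at the site $j$. From now on $M,s,\chi,f$ are the
objects it provides, so that \eqref{E:gain2} holds with $\phi=\phi^0$.

\smallskip
\noindent\textit{Step 2: a lower bound on $M$.}
The shell $S_{k-2}$ has at most $(3D^{16})^d$ sites, so \eqref{E:match} gives
$[\phi^0]_{x_*}\ge\tau$. By \eqref{E:doubling}, \eqref{E:match}, and (i), the norm of
$\phi^0$ on $S_{k-\kappa}\cup\dots\cup S_{k+\kappa}$ is at most $4e^N$. We apply
Proposition~\ref{P:uc} with $\Theta=\Lambda_0(x_*)$, $x_0\in K+j$, $Q$ a constant multiple
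of $w$, and $\rho=\min(\delta,\rho_0)$. We choose $\kappa$ so that the ball
$\Omega=B_{CQ}(x_0)$ lies in the shells just named. Together with \eqref{E:mass}, this gives
\begin{equation}\label{E:lower}
M^2\ge e^{-CN\log w}.
\end{equation}

\smallskip
\noindent\textit{Step 3: an upper bound on $M$.}
We have $(H^s-E)\phi^0=-f$. Pair this equation with $\phi^s$ times a cutoff that equals one
on $\Omega_{k+W-1}$ and whose gradient is supported well inside $S_{k+W}$. By
\eqref{E:match} and interior estimates,
\begin{equation}\label{E:green}
|\langle\phi^s,f\rangle|\le C\tau^{2W}\le e^{-2W}.
\end{equation}

The difference $\psi=\phi^s-\phi^0$ solves $(H^s-E)\psi=f$. By \eqref{E:match}, it obeys
$[\psi]_x\le1$ in $S_{k-W}\cup\dots\cup S_{k+W}$. Put $\tau_0=\exp(-L_0^{3/4})$. By (c) and
goodness, each site $x$ with $2L_0\le|x-j|\le Ww/2$ is regular for $H^s$ at a scale between
$L_0$ and $\min(\ell,|x-j|/2)$. The corresponding box misses the support of $f$. So
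$[\psi]_x\le\tau_0[\psi]_{x'}$ for some $x'$ with $|x'-x|\le\ell$. Iterate this until we
reach a site at distance less than $2L_0$ from $j$ or have made $W$ steps. The result is
$$
[\psi]_x\le\tau_0\|\psi\|_{\Lambda_{2L_0}(j)}+\tau_0^W,\qquad 2L_0\le|x-j|\le4L_0 .
$$
Let $\theta$ equal one on $\Lambda_{2L_0}(j)$, be supported in $\Lambda_{4L_0}(j)$, and
satisfy $(\nabla\theta)^2\le1$. Then
\begin{equation}\label{E:error}
\int(\nabla\theta)^2\psi^2\le\tau_0\|\theta\psi\|^2+e^{-2W}
\le2\tau_0\|\theta\psi-\chi\|^2+C\tau_0M^2+e^{-2W}.
\end{equation}
On the other hand, (b), Lemma~\ref{L:jacobi}, and \eqref{E:gain2} give
\begin{align*}
\gamma\|\theta\psi-\chi\|^2&\le\langle\theta\psi-\chi|H^s-E|\theta\psi-\chi\rangle\\
&=\int(\nabla\theta)^2\psi^2+\langle\psi,f\rangle-2\langle\chi,f\rangle
+\langle\chi|H^s-E|\chi\rangle\\
&\le\int(\nabla\theta)^2\psi^2+\langle\phi^s,f\rangle-cM^2 .
\end{align*}
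Insert \eqref{E:green} and \eqref{E:error}. For large $L_0$ the terms containing $\tau_0$
can be absorbed, leaving $M^2\le Ce^{-2W}$. Since $W=DN$, this contradicts \eqref{E:lower}.
\end{proof}

\begin{lemma}\label{L:collar}
The probability that a given collar is clean and has $\nu_J\ge1$ is at most $e^{-\ell^2}$.
\end{lemma}

\begin{proof}
Suppose that this event occurs. The sequence $\nu_2,\dots,\nu_J$ is monotone with values in
$\{1,\dots,D\}$, and $J=4D^2W$. So it takes a constant value $p$ on some interval
$[k',k'+(D+2)W]$. Let $\phi$ be a solution on $\Omega_J$ that falls at $J$. Its shell norms
decrease, and $\|\phi\|_1\le e^{D^{24}}\|\phi\|_J$ by \eqref{E:inside}. Hence
$$
\sum_{\kappa<k\le J}\log\frac{\|\phi\|_{k-\kappa}}{\|\phi\|_k}\le\kappa D^{24}\le NW .
$$
All terms are positive. So there is $k_0\in[k',k'+W)$ such that $\phi$ satisfies
\eqref{E:doubling} at each of $k_i=k_0+iW$, $1\le i\le D$.

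Now fix $p$, $k_0$, and all the variables $a_{j,s}$. Let $\mathcal E$ be the set of those
$\sigma$ for which the collar is clean, $\nu_{k_i}=p$ for $0\le i\le D+1$, and for each
$1\le i\le D$ some solution on $\Omega_{k_i}$ falls at $k_i$ and satisfies
\eqref{E:doubling} there. Let $\Gamma_i=\{j:|j-z|\le r_{k_i}+R\}$, and let $\mathcal E_i$
consist of the $\sigma$ that agree on $\Gamma_i$ with an element of $\mathcal E$. Then
$\mathcal E\subset\mathcal E_{i+1}\subset\mathcal E_i$. We claim that
\begin{equation}\label{E:step}
\PP(\mathcal E_{i+1})\le(1-cw^{-d})\,\PP(\mathcal E_i),\qquad1\le i\le D .
\end{equation}

Fix values on $\Gamma_i$ that occur in $\mathcal E$. They determine the operator on
$\Omega_{k_i}$, so we may choose $\phi_*$ and $x_*$ depending on these values alone.
Consider an extension to $\Gamma_{i+1}$ that occurs in $\mathcal E$, say as the restriction
of $\hat\sigma\in\mathcal E$. Apply Lemma~\ref{L:drop} to $\hat\sigma$. It provides a site
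$j\in\Gamma_{i+1}\setminus\Gamma_i$ with $|j-x_*|\le4w$, and a change of $\sigma_j$ that
makes $\nu_{k_{i+1}}<p$. Since $\nu_{k_{i+1}}$ depends only on the values on $\Gamma_{i+1}$,
the changed extension does not occur in $\mathcal E$. Each extension arises in this way at
most $n(8w+1)^d$ times, and all extensions are equally likely. This proves \eqref{E:step}.

It follows that $\PP(\mathcal E)\le(1-cw^{-d})^D\le e^{-c\ell^3}$. There are at most $DJ$
choices of $(p,k_0)$, and $DJ$ is polynomial in $\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:msa}]
It suffices to consider the origin. First let $L_0\le L<L_0^A$. By Theorem~\ref{T:tail},
$\lambda_L\ge E_0+2\gamma$ except with probability $CL^d\exp(-c(\log L_0)^d)$. This is at
most $L^{-\alpha}$ because $d\ge2$. When $\lambda_L\ge E_0+2\gamma$, we use
Lemma~\ref{L:jacobi} with $\theta(y)$ equal to $e^{-3\gamma|y|}$ times a cutoff that is one
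on $\Lambda_{L-1}$. On that box $(\nabla\theta)^2\le\frac\gamma2\theta^2$, so every solution
on $\Lambda_L$ obeys
$$
[\phi]_0\le C\gamma^{-1/2}L^{d/2}e^{-3\gamma L}\max_{|y|\le L}[\phi]_y .
$$
As $\gamma L\ge L^{3/4}$, the origin is $L$-regular.

Now let $L\ge L_0^A$ and $\ell=\lfloor L^{1/A}\rfloor$, so that
$D^{50}=\ell^A\le L\le2\ell^A$. By \eqref{E:bad} and independence, the probability that
$\Lambda_{2L}$ contains $\ell$ bad sites at mutual distances greater than $4\ell^2$ is at
most $(CL^d\ell^{d-\alpha})^\ell\le e^{-\ell}$. By Lemma~\ref{L:collar}, the probability
that some clean collar in $\Lambda_{2L}$ has $\nu_J\ge1$ is also at most $e^{-\ell}$. We
show that the origin is $L$-regular outside these two events. Since
$2e^{-\ell}\le L^{-\alpha}$, this will complete the induction.

The bad sites of $\Lambda_{2L}$ are covered by fewer than $\ell$ boxes of radius $4\ell^2$,
so there are at most $w^d$ of them. Make each of these boxes the core of a collar. If the
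outer boxes $\Omega_{J+1}$ of two collars meet, and their cores have radii $r$ and $r'$,
replace the two cores by one of radius $r+r'+(J+1)w$ that contains both. This preserves the
sum of the outer radii, which is at most $D^{16}$. Repeat until the outer boxes are
disjoint, and keep the collars that meet $\Lambda_L$. They lie in $\Lambda_{2L}$ and are
clean, so each has $\nu_J=0$.

For a site $x$, let $\varrho(x)$ be the number of integers in $[1,|x|]$ that are not of the
form $|y|$ with $y$ a site of an outer box. Then $\varrho$ is $1$-Lipschitz, it is constant
on each outer box, and $\varrho(x)\ge|x|-3D^{16}$. Let $\mathcal G$ be the set of sites of
$\Lambda_L$ outside all the boxes $\Omega_{J-1}$. Given a solution $\phi$ on $\Lambda_L$, put
$$
\gamma'=\gamma+2L^{-1/4},\qquad m=\max_{x\in\mathcal G}e^{-\gamma'\varrho(x)}[\phi]_x .
$$

If $m>0$, this maximum cannot be attained at a site with $|x|\le L-3D^{16}$. Indeed, suppose
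first that $x$ lies in the shell $S_J$ of a collar. Since $\nu_J=0$,
Lemma~\ref{L:shell}(ii) gives $[\phi]_x\le\tau\|\phi\|_{J+1}$, so some site of $S_{J+1}$
gives a larger value. Otherwise $x$ is $\ell$-regular and all sites within distance $\ell$
of it belong to $\mathcal G$. One of them gives a larger value, because
$\gamma'\ell<\gamma\ell+\ell^{3/4}$. Consequently,
$$
m\le e^{-\gamma'(L-6D^{16})}\max_{|y|\le L}[\phi]_y .
$$
If $0\in\mathcal G$, then $[\phi]_0\le m$. If not, the origin lies in a collar on which
$\varrho=0$, and \eqref{E:inside} gives $[\phi]_0\le e^{D^{24}}\|\phi\|_J\le e^{2D^{24}}m$.
Since $6D^{16}+2D^{24}\le L^{3/4}$, the origin is $L$-regular in both cases.
\end{proof}

\section{Spectral and Dynamical Localization}\label{S:4}

We now fix $L_0$, and with it $\gamma$, and allow constants to depend on them. It remains to
treat all energies at once. Write $m_L(\phi)=\max_{|y|\le5L}[\phi]_y$.

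\begin{prop}\label{P:all}
Let $L$ be large and $\ell=\lfloor L^{1/10}\rfloor$. With probability at least
$1-\exp(-L^{1/(11A)})$, the following holds for all $E\in[E_0,E_0+\gamma]$ and all solutions
of $H_\omega\phi=E\phi$ on $\R^d$. If $[\phi]_0>e^{-\ell}m_L(\phi)$, then
$$
[\phi]_x\le e^{-\gamma L/3}m_L(\phi)\quad\text{for }2L\le|x|\le4L .
$$
\end{prop}

\begin{proof}
Suppose that $x$ is $\ell$-regular at an energy $E'$ with $|E-E'|\le e^{-\ell^2}$. Use
\eqref{E:solve} at energy $E'$, with $g=(E-E')\phi$, to correct $\phi$ to a solution at that
energy on $\Lambda_\ell(x)$. This gives
\begin{equation}\label{E:stable}
[\phi]_x\le e^{-\gamma\ell}\max_{|y-x|\le\ell}[\phi]_y .
\end{equation}

Choose an $e^{-\ell^2}$-dense set of at most $2e^{\ell^2}$ energies in $[E_0,E_0+\gamma]$.
We exclude the event that, for one of them, $\Lambda_L$ contains $\ell^2$ sites that are not
$\ell$-regular and have mutual distances greater than $3\ell$. By Proposition~\ref{P:msa},
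its probability is at most
$$
2e^{\ell^2}\bigl(CL^de^{-\ell^{1/A}}\bigr)^{\ell^2}\le e^{-\ell}.
$$

Next consider the energies $\min(\lambda,E_0+\gamma)$, where $\lambda$ is a Dirichlet
eigenvalue of $H_\omega$ on $\Lambda_L$. There are at most $CL^d$ of them, and they are
independent of the operator outside $\Lambda_{L+2R}$. We exclude the event that some site
with $3L/2\le|x|\le9L/2$ fails to be $\ell$-regular at one of these energies. Its
probability is at most $CL^{2d}e^{-\ell^{1/A}}$.

Let $\phi$ and $E$ be as in the statement, and let $E'$ be the nearest energy in the dense
set. On the sites of $\Lambda_L$ that are not $\ell$-regular at $E'$, the norm $|x|$ takes
at most $7\ell^3$ values. So it misses $3\ell^6$ consecutive integers in $[1,L]$; let $r$ be
a middle one. Iterating \eqref{E:stable} gives $[\phi]_x\le e^{-\gamma\ell^6}m_L(\phi)$ for
$|x|=r$. Cutting $\phi$ off in this layer, we obtain $\tilde\phi$ supported in $\Lambda_L$
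with
$$
\|(H_\omega-E)\tilde\phi\|\le CL^de^{-\gamma\ell^6}m_L(\phi)\le e^{-\ell^2}\|\tilde\phi\| .
$$
Hence $E$ is within $e^{-\ell^2}$ of one of the energies $\min(\lambda,E_0+\gamma)$. So
\eqref{E:stable} holds whenever $3L/2\le|x|\le9L/2$. Iterating it
$\lfloor L/(2\ell)\rfloor$ times finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:finite}]
By the Borel--Cantelli lemma, almost surely the event of Proposition~\ref{P:all} occurs for
all large $L$. Let $\phi\not\equiv0$ be a polynomially bounded solution with energy in
$[E_0,E_0+\gamma]$. By unique continuation $[\phi]_0>0$. So the hypothesis of the
proposition holds for all large $L$, and $\phi$ decays exponentially. Spectrally almost
every energy admits a nonzero polynomially bounded solution \cite[Section~C.5]{s}. Therefore
the spectrum in this interval is pure point, with exponentially decaying eigenfunctions.

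Let $\{\phi_i\}$ be a real orthonormal eigenbasis of the range of $\Pi_\omega$. Since the
potential is bounded,
$\sum_i[\phi_i]_y^2=\operatorname{tr}(\mathbf 1_y\Pi_\omega\mathbf 1_y)\le C$ for every $y$.
Thus
$$
\sup_t\bigl\|\mathbf 1_xe^{-itH_\omega}\Pi_\omega\mathbf 1_0\bigr\|
\le\sum_i[\phi_i]_x[\phi_i]_0\le C .
$$
For large $|x|$, take $L=\lfloor|x|/2\rfloor$. On the event of Proposition~\ref{P:all}, the
middle sum is at most $e^{-\ell}\sum_im_L(\phi_i)^2\le CL^de^{-\ell}$. Taking expectations
and using stationarity, we obtain \eqref{E:dyn} with $\zeta=1/(12A)$.
\end{proof}

\end{document}
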